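\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Mo}{M^{\circ}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{redthm}{Reduction Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Uniqueness of Static Axisymmetric Black Holes in Anti-de Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
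\maketitle

\begin{abstract}
\noindent We prove the axisymmetric case of the uniqueness conjecture for static vacuum black holes with negative cosmological constant in four spacetime dimensions. A solution with round conformal infinity is anti-de Sitter or Schwarzschild--anti-de Sitter as soon as its mass aspect function is invariant under the rotations about one axis. Nothing is assumed about the mass, the topology of the exterior, or the number and surface gravities of the horizons. The proof treats the connection coefficients of the rotation orbits as solutions of Riccati equations forced by the lapse. Eliminating them leaves three scalar elliptic equations, to which the maximum principle applies one after another. The Codazzi constraint on the sphere at infinity carries the conclusion of the first into the boundary condition of the second.
\end{abstract}

\tableofcontents

\section{Introduction}

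A static spacetime is a product $\R\times M$ with metric $-N^2dt^2+g$, where $g$ is a Riemannian metric and the lapse $N$ is a function on the $3$-manifold $M$. With the cosmological constant normalized to $\Lambda=-3$, the vacuum Einstein equations read
\begin{equation}\label{static}
\nabla^2N=N(\Ric_g+3g),\qquad \Delta N=3N .
\end{equation}
Black hole horizons are the components of $\partial M$, on which $N$ vanishes. For $\Lambda=0$, the theorems of Israel \cite{Israel} and of Bunting and Masood-ul-Alam \cite{BM} say that every asymptotically flat static vacuum black hole is Schwarzschild. The corresponding question for $\Lambda<0$ goes back to Boucher, Gibbons and Horowitz \cite{BGH}.

\begin{question*}[Static uniqueness problem]
Let $(M,g,N)$ solve \eqref{static}, with $N>0$ in the interior and $N=0$ on the compact boundary $\partial M$. Suppose that the conformal infinity of the spacetime is the round cylinder $\R\times S^2$. Must $(M,g,N)$ be one of the two examples below?
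\end{question*}

Both examples have the form
\begin{equation}\label{SAdS}
g=\frac{dr^2}{V}+r^2h_0,\qquad N=\sqrt V,\qquad V=1+r^2-\frac{2m}{r},
\end{equation}
where $h_0$ is the unit round metric on $S^2$.
\begin{enumerate}
\item Anti-de Sitter space has $m=0$. Here $M$ is hyperbolic space and there is no horizon.
\item Schwarzschild--anti-de Sitter space has $m>0$. Here $M=\{r\ge r_h\}$, where $r_h$ is the positive zero of $V$.
\end{enumerate}

When $\partial M$ is empty the answer is yes, by \cite{BGH,CH,Qing,Wang}. In the presence of horizons much less is known. Chru\'sciel and Simon \cite{CS} compared a solution with a model of the same surface gravity, and proved a reverse Penrose inequality when the model has nonpositive mass. Lee and Neves \cite{LN} and Borghini \cite{Borghini} obtained uniqueness theorems in that range, which concerns conformal infinities of higher genus. The Penrose inequality for spherical infinity has recently been announced \cite{OAI}, but the reverse inequality of \cite{CS} does not cover the positive masses that occur there. Harvie and Wang \cite{HW} derived rigidity statements from a Minkowski inequality, under a restriction on the horizon in the spherical case. Kodama \cite{Kodama} established perturbative uniqueness. Unique continuation from infinity \cite{AH,Biquard} gives uniqueness when the mass aspect is constant. Roundness of the conformal infinity cannot be dropped \cite{ACD}.

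To our knowledge the Question has remained open even for axisymmetric solutions. For $\Lambda=0$ that case reduces to a linear equation, because the area element of the symmetry orbits is harmonic on the orbit space and can be used as a coordinate. For $\Lambda\neq0$ it is not harmonic, and this reduction is lost. The sign of $\Lambda$ also matters: for $\Lambda>0$, axisymmetric static black binaries have been found numerically \cite{DGSW}; see also the recent non-rigidity result \cite{LR}.

\subsubsection*{Summary of Main Results}

We answer the Question affirmatively for all axisymmetric solutions. In particular, no axisymmetric static vacuum spacetime with this conformal infinity contains more than one black hole. It is enough to assume the symmetry for a single function on the sphere at infinity, the mass aspect. The precise statement is in Section \ref{sec-main}.

Let $\xi$ generate the rotations, let $X=|\xi|$, and let $E=\Ric_g+2g$. The proof studies the functions
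\[
P=|\nabla X|^2-X^2,\qquad f=N^2E(\xi,\xi),\qquad k=P+2E(\xi,\xi).
\]
The function $k$ equals $1$ on the examples. In general it solves an elliptic equation with no zeroth order term, and it equals $1$ on the axis and at infinity. This would force $k\equiv1$ at once, except that the equation is singular at critical points of $N$. The other two functions exclude such points off the axis. The function $P$ is a subsolution, and this gives a sign to one component of the stress tensor at infinity. The Codazzi constraint transfers the sign to a second component, which is the boundary value of the supersolution $f$. Hence $f\ge0$, and this inequality says exactly that $\ip{\nabla N}{\nabla X}\ge NX$.

\subsubsection*{Comparison with the Framework in \cite{Ellithy}}

Our strategy has parallels in Ellithy's work \cite{Ellithy} on the Bartnik extension problem near Schwarzschild spheres; see also \cite{AAEH}. He exploits the fact that in dimension three the static equations express the whole curvature tensor through the lapse. The connection coefficients of an equidistant foliation then obey Riccati equations forced by the lapse, and the Gauss and Codazzi equations act as constraints on the boundary sphere. He eliminates the connection coefficients and shows, by a comparison argument, that the remaining scalar equation has no kernel. The present setting differs in three ways.
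\begin{itemize}
\item In \cite{Ellithy} the elimination is performed after linearizing, and the result is local. We perform it on the nonlinear equations, using the foliation by rotation orbits, and the result is global.
\item The comparison of ordinary differential equations, one for each spherical harmonic, is replaced by the maximum principle.
\item The geodesic gauge and the Codazzi constraint are used at conformal infinity. There the constraint is a source of positivity.
\end{itemize}

\subsubsection*{Comparison with the Proofs in \cite{BGH} and \cite{Robinson}}

The equation for $P$ is the identity for $|\nabla N|^2-N^2$ used in \cite{BGH,CS,Qing,Wang}, with the roles of the two Killing fields exchanged. Such an exchange is familiar from the construction of the AdS soliton \cite{HM}. As in Robinson's proof \cite{Robinson} of Israel's theorem, the goal is to show that $g$ is locally conformally flat, and the gradient of $k$ measures the failure of this property. We have not found the equations for $f$ and $k$ in the literature.

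\begin{remark}
We do not answer the Question for solutions with no continuous symmetry. Our theorem shows that the mass aspect of any counterexample has a finite symmetry group. Statements on extending isometries of conformal infinity with no hypothesis on the mass aspect appear in \cite{AH}, which has an erratum. We do not use them.
\end{remark}

\section{Preliminaries}

\subsection{Properties of Static Triples}

\begin{defn}
A \emph{static triple} $(M,g,N)$ consists of a smooth connected Riemannian $3$-manifold with compact, possibly empty, boundary, and a smooth function $N$ that solves \eqref{static}, is positive in the interior and vanishes on $\partial M$. It is \emph{asymptotically anti-de Sitter} if the complement of a compact set is a collar $(0,x_0)\times S^2$ on which
\begin{equation}\label{gauge}
g=x^{-2}(dx^2+h_x),\qquad N=x^{-1}n_x .
\end{equation}
Here the metrics $h_x$ and the functions $n_x$ on $S^2$ are smooth up to $x=0$, the metric $h_0$ is the unit round metric, and $n_0=1$.
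\end{defn}

Formula \eqref{gauge} is the usual geodesic gauge at conformal infinity \cite{GL}. Smoothness up to $x=0$ is no restriction once the spacetime has a $C^2$ conformal compactification with this boundary \cite{CDLS}.

The function $N$ is proper. On $\partial M$ we have $\nabla^2N=0$, so $|\nabla N|$ is constant on each boundary component. The constant is positive: along a geodesic, \eqref{static} is a linear second order equation for $N$, so $N$ and $\nabla N$ cannot vanish at the same point. The scalar curvature is $-6$, and therefore the tensor
\begin{equation}\label{defE}
E:=\Ric_g+2g=N^{-1}\nabla^2N-g
\end{equation}
is trace-free and divergence-free. The Riemannian metric $N^2d\tau^2+g$ on $\R\times\operatorname{int}M$ is Einstein.

We need one topological fact. It is a case of topological censorship \cite{GSWW}, and we prove it in the Appendix.

\begin{lem}\label{simply}
The interior of an asymptotically anti-de Sitter static triple is simply connected.
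\end{lem}

\subsection{The Expansion at Infinity}

Write $N^2d\tau^2+g=x^{-2}(dx^2+\gamma_x)$, where $\gamma_x=n_x^2d\tau^2+h_x$. We use the Fefferman--Graham expansion \cite{FG,Graham}. For a smooth conformally compact Einstein metric in dimension four, the coefficient of $x$ in $\gamma_x$ vanishes. The coefficients of $x^2$ and $x^4$ are determined by $\gamma_0$. The coefficient of $x^3$ is trace-free and divergence-free with respect to $\gamma_0$. Comparing with anti-de Sitter space, which has the same $\gamma_0$, we get
\begin{equation}\label{FG}
n_x^2=\Big(1+\frac{x^2}4\Big)^2+t_0\,x^3+O(x^5),\qquad
h_x=\Big(1-\frac{x^2}4\Big)^2h_0+t\,x^3+O(x^5).
\end{equation}
The function $t_0$ and the symmetric tensor $t$ on $S^2$ satisfy
\begin{equation}\label{constraints}
t_0+\tr_{h_0}t=0,\qquad \dv_{h_0}t=0 .
\end{equation}
The second equation is the limit of the contracted Codazzi equation on the level sets of $x$.

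\begin{defn}
The \emph{mass aspect} is the function $-\frac34t_0$ on $S^2$. For the metrics \eqref{SAdS} it is the constant $m$.
\end{defn}

We will also use the following known results.

\begin{thm}\label{cited}
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Biquard \cite{Biquard})} Let $Y$ be a closed $3$-manifold. Let $x^{-2}(dx^2+\gamma_x)$ and $x^{-2}(dx^2+\gamma_x')$ be Einstein metrics on $(0,x_0)\times Y$, with $\gamma_x$ and $\gamma_x'$ smooth up to $x=0$. If $\gamma_x-\gamma_x'=O(x^4)$, then $\gamma_x=\gamma_x'$ for all small $x$.
\item \textup{(DeTurck--Kazdan \cite{DK}, Nomizu \cite{Nomizu})} Riemannian Einstein metrics in dimension at least three are real analytic. On a simply connected real analytic Riemannian manifold, a Killing field defined on a connected open set extends to a global Killing field.
\item \textup{(Circularity, \cite[Theorem 7.1.1]{Wald})} Let two Killing fields of a four-dimensional Einstein spacetime commute, and let one of them vanish somewhere. Then the $2$-planes orthogonal to both are integrable.
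\end{enumerate}
\end{thm}

\subsection{The Main Theorem}\label{sec-main}

\begin{mainthm}
Let $(M,g,N)$ be an asymptotically anti-de Sitter static triple. Assume one of the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The mass aspect is invariant under the rotations of $S^2$ about some axis.
\item The metric $g$ has a nonzero Killing field $\xi$ with $\xi(N)=0$.
\end{enumerate}
Then $(M,g,N)$ is isometric to anti-de Sitter space, or to Schwarzschild--anti-de Sitter space with mass $m>0$.
\end{mainthm}

\section{Extension of the Symmetry to the Interior}\label{sec-symmetry}

In this section we show that either hypothesis produces a circle action on $M$. Recall that for a Killing field $\xi$, the pair $(\xi,\nabla\xi)$ satisfies a linear ordinary differential equation along every curve, with coefficients given by the curvature. Consequently a Killing field extends smoothly to any boundary up to which the metric is smooth.

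\begin{lem}
Hypothesis \textup{(ii)} implies hypothesis \textup{(i)}.
\end{lem}
\begin{proof}
The field $\xi$ is Killing for $N^{-2}g=n_x^{-2}(dx^2+h_x)$, so it extends smoothly to $x=0$. It annihilates $1/N=x/n_x$, so it is tangent to $\{x=0\}$. Its restriction there is a Killing field of $h_0$. The restriction is not zero, because a Killing field that vanishes on a hypersurface vanishes identically.

Near infinity there is only one defining function $x$ with $|dx|_{x^2g}=1$ and $x^2g|_{TS^2}=h_0$ at $x=0$ \cite{GL}. The flow of $\xi$ therefore preserves $x$ and the curves orthogonal to its level sets. So the flow acts near $x=0$ by rotations of the factor $S^2$, and it preserves $t_0$.
\end{proof}

From now on we assume (i). Let $(\theta,\varphi)$ be polar coordinates on $S^2$ about the axis in (i).

\begin{prop}\label{action}
There is a Killing field $\xi$ on $M$ with $\xi(N)=0$ which equals $\partial_\varphi$ on the collar. Put
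\[
X=|\xi|,\qquad \cA=\{X=0\},\qquad \Mo=M\setminus(\cA\cup\partial M).
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item The axis $\cA$ is a one-dimensional submanifold, and $|\nabla\xi|^2=2$ on $\cA$. In particular $\Mo$ is connected and dense.
\item Locally on $\Mo$ we have $g=q+X^2d\varphi^2$ and $\xi=\partial_\varphi$, where $q$ is a metric on a surface and $N$ and $X$ are functions on that surface.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathsf R$ be a rotation about the axis. By (i) and \eqref{constraints}, the tensor $\mathsf R^*t-t$ is trace-free and divergence-free on $S^2$. Such a tensor is the real part of a holomorphic quadratic differential, so it vanishes. Thus $\mathsf R^*\gamma_x-\gamma_x=O(x^5)$. Theorem \ref{cited}(a), with $Y=S^1\times S^2$, gives $\mathsf R^*\gamma_x=\gamma_x$ for small $x$.

The curves along which only $x$ varies are geodesics of $N^2d\tau^2+g$, and the coordinate vector fields of $Y$ are Jacobi fields along them. By analyticity of the metric, $\gamma_x$ is analytic in $x\in(0,x_0)$ at each point of $Y$. Hence $\mathsf R^*\gamma_x=\gamma_x$ on the whole collar.

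By Lemma \ref{simply} and Theorem \ref{cited}(b), $\partial_\varphi$ extends to a Killing field $\xi$ of $N^2d\tau^2+g$ on $\R\times\operatorname{int}M$. It commutes with $\partial_\tau$ and is orthogonal to it on the collar, hence everywhere by analyticity. So $\xi$ is a Killing field of $g$ with $\xi(N)=0$, and it extends smoothly to $\partial M$. It is tangent to the compact level sets of $N$, so it is complete.

An isometry of a connected manifold is determined by its $1$-jet at one point. By inspection of the collar, the flow of $\xi$ therefore has least period $2\pi$. For the same reason, the linearized flow at any zero of $\xi$ has least period $2\pi$. It is thus a rotation with unit angular speed, which proves (a).

Finally, $\xi$ vanishes at the poles in the collar. Theorem \ref{cited}(c), applied to $\partial_t$ and $\xi$ in the metric $-N^2dt^2+g$, shows that $\xi^\perp$ is integrable. This proves (b).
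\end{proof}

\section{Reduction of the Problem}\label{sec-reduction}

We now derive the three scalar equations. Define smooth functions on $M$ by
\begin{equation}\label{Pfk}
P=\tfrac12|\nabla\xi|^2-X^2,\qquad f=N^2E(\xi,\xi),\qquad k=P+2E(\xi,\xi).
\end{equation}
On $M\setminus\cA$ put $\mu=E(\xi,\xi)/X^2$. By Proposition \ref{action}(b), $\frac12|\nabla\xi|^2=|\nabla X|^2$ there. By Proposition \ref{action}(a),
\begin{equation}\label{innerbc}
P=k=1\ \text{ on }\cA,\qquad f=0\ \text{ on }\cA\cup\partial M .
\end{equation}
For the metrics \eqref{SAdS} one has $\mu=m/r^3$, $P=1-2m\sin^2\theta/r$ and $k=1$.

\begin{redthm}
The following hold on $\Mo$:
\begin{align}
\ip{\nabla N}{\nabla X}&=(1+\mu)NX,\label{R0}\\
\dv\big(NX^{-2}\nabla P\big)&=2N|E|^2,\label{R1}\\
\dv\big(N^{-1}X^{-2}\nabla f\big)&=-2N|E|^2,\label{R2}\\
N\nabla k&=-2X^2\big(E(\nabla N)+2\mu\nabla N\big).\label{R3}
\end{align}
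At the points of $\Mo$ where $\nabla N\ne0$ we also have
\begin{equation}\label{R4}
\Delta k+\Big\langle 3\frac{\nabla N}{N}+U,\nabla k\Big\rangle=0,\qquad
U:=-4\frac{\nabla X}{X}+\frac{2N\big(\mu\nabla N-E(\nabla N)\big)}{|\nabla N|^2}.
\end{equation}
\end{redthm}

These are local statements, so we work on the surface of Proposition \ref{action}(b). Let $D$ be the connection of $q$, and identify vectors with $1$-forms. For a vector field $v$ on the surface, $\dv_gv=X^{-1}\dv_q(Xv)$. Put
\[
\alpha=d\log N,\qquad \beta=d\log X,\qquad W=NX .
\]
The $1$-form $\beta$ carries the connection coefficients of the orbits. The tensor $E$ has no mixed components, its eigenvalue along $\xi$ is $\mu$, and its trace is zero. Its restriction to the surface is therefore $T-\frac\mu2q$ with $T$ trace-free, and
\begin{equation}\label{normE}
|E|^2=|T|^2+\tfrac32\mu^2 .
\end{equation}

\begin{lem}\label{riccati}
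We have $\ip\alpha\beta=1+\mu$ and
\begin{align}
D\alpha&=\phantom{-}T+\big(1-\tfrac\mu2\big)q-\alpha\otimes\alpha,\label{Da}\\
D\beta&=-T+\big(1-\tfrac\mu2\big)q-\beta\otimes\beta,\label{Db}\\
d\mu&=T(\beta-\alpha)-\tfrac32\mu(\alpha+\beta),\label{dmu}\\
\dv_qT&=-\tfrac12T(\alpha+\beta)+\tfrac34\mu(\beta-\alpha).\label{divT}
\end{align}
This system is invariant under the exchange $(\alpha,\beta,T,\mu)\mapsto(\beta,\alpha,-T,\mu)$.
\end{lem}
\begin{proof}
Let $e=\xi/X$. Since $\nabla^2N(e,e)=\ip{dN}{dX}/X$, the $(e,e)$ component of \eqref{defE} is $\ip\alpha\beta=1+\mu$. The surface components of \eqref{defE} are \eqref{Da}.

Let $K$ be the Gauss curvature of $q$. The formulas for the Ricci tensor of a warped product give
\[
Kq-\frac{D^2X}{X}=T-\Big(2+\frac\mu2\Big)q,\qquad -\frac{\Delta_qX}{X}=\mu-2 .
\]
Taking the trace of the first equation gives $K=-1-\mu$, and \eqref{Db} follows.

Differentiating $\ip\alpha\beta=1+\mu$ gives
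\[
d\mu=T(\beta-\alpha)+\big(1-\tfrac\mu2\big)(\alpha+\beta)-(1+\mu)(\alpha+\beta),
\]
which is \eqref{dmu}. The surface components of $\dv_gE=0$ are
\[
\dv_q\big(T-\tfrac\mu2q\big)+\big(T-\tfrac\mu2q\big)(\beta)-\mu\beta=0 .
\]
Substituting \eqref{dmu} gives \eqref{divT}. The invariance is immediate.
\end{proof}

\begin{proof}[Proof of the Reduction Theorem]
Equation \eqref{R0} is contained in Lemma \ref{riccati}. Define
\[
A=-T\alpha+\tfrac\mu2\alpha=-E(\alpha),\qquad B=T\beta+\tfrac\mu2\beta .
\]
From \eqref{dmu} and \eqref{divT} we get $\dv_qT+\frac12d\mu=-T\alpha-\frac32\mu\alpha$. Together with \eqref{Db}, this gives
\begin{align*}
\dv_qB&=\big\langle\dv_qT+\tfrac12d\mu,\beta\big\rangle+\ip{T}{D\beta}+\tfrac\mu2\dv_q\beta\\
&=-T(\alpha,\beta)-\tfrac32\mu(1+\mu)-|T|^2-T(\beta,\beta)+\tfrac\mu2\big(2-\mu-|\beta|^2\big).
\end{align*}
On the other hand,
\[
\ip{B}{\alpha+\beta}=T(\alpha,\beta)+T(\beta,\beta)+\tfrac\mu2\big(1+\mu+|\beta|^2\big).
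\]
The sum of these two expressions is $-|T|^2-\frac32\mu^2$. The exchange in Lemma \ref{riccati} takes $B$ to $A$. Since $d\log W=\alpha+\beta$, we conclude from \eqref{normE} that
\begin{equation}\label{AB}
\dv_q(WA)=\dv_q(WB)=-W|E|^2 .
\end{equation}

Next, $P=X^2(|\beta|^2-1)$ and $f=W^2\mu$. Equations \eqref{Db} and \eqref{dmu} give
\begin{equation}\label{dPdf}
dP=-2X^2B,\qquad d\mu+2\mu(\alpha+\beta)=A+B,\qquad df=W^2(A+B).
\end{equation}
Equations \eqref{R1} and \eqref{R2} follow from \eqref{AB} and \eqref{dPdf}. For $k=P+2X^2\mu$ we find
\begin{equation}\label{dk}
dk=2X^2Z,\qquad Z:=A-2\mu\alpha=-T\alpha-\tfrac32\mu\alpha,
\end{equation}
which is \eqref{R3}.

It remains to compute the divergence of $Z$. The definitions give
\[
\ip A\alpha=\ip Z\alpha+2\mu|\alpha|^2,\qquad
\ip B\alpha=\mu(1+\mu)-\ip A\beta=-\ip Z\beta-\mu(1+\mu).
\]
The middle equation in \eqref{dPdf} then yields
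\[
\ip{d\mu}{\alpha}=\ip{Z}{\alpha-\beta}-3\mu(1+\mu).
\]
The equation $\Delta N=3N$ says that $\dv_q(W\alpha)=3W$. Using \eqref{AB} we obtain
\[
W^{-1}\dv_q(WZ)=-|E|^2-6\mu-2\ip{d\mu}\alpha=6\mu^2-|E|^2+2\ip Z{\beta-\alpha},
\]
that is,
\begin{equation}\label{divZ}
\dv_qZ=\ip Z{\beta-3\alpha}+\tfrac92\mu^2-|T|^2 .
\end{equation}

The last two terms also contain a factor of $Z$. Since $T$ is symmetric and trace-free in dimension two, $|T\alpha|^2=\frac12|T|^2|\alpha|^2$. By \eqref{dk}, $T\alpha=-Z-\frac32\mu\alpha$. Hence
\[
\big(\tfrac92\mu^2-|T|^2\big)|\alpha|^2=-2\ip Z{Z+3\mu\alpha}.
\]
Where $\alpha\neq0$, it follows that
\[
\Delta_gk=2X^2\big(\dv_qZ+3\ip Z\beta\big)=\Big\langle dk,\;4\beta-3\alpha-\frac{2(Z+3\mu\alpha)}{|\alpha|^2}\Big\rangle .
\]
As $Z+3\mu\alpha=\mu\alpha-E(\alpha)$, this is \eqref{R4}.
\end{proof}

\section{Proof of the Main Theorem}

We first compute the behaviour of $P$, $f$ and $k$ at infinity. Then we apply the maximum principle to each of them in turn, and finally we identify the metric.

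\subsection{The Boundary Values at Infinity}

Put $t_\theta=t(\partial_\theta,\partial_\theta)$ and $t_\varphi=t(\partial_\varphi,\partial_\varphi)/\sin^2\theta$. These are bounded functions of $\theta$. The constraints \eqref{constraints} give
\begin{equation}\label{codazzi}
t_0+t_\theta+t_\varphi=0,\qquad \frac{d}{d\theta}\big(t_\theta\sin\theta\big)=t_\varphi\cos\theta .
\end{equation}

\begin{lem}\label{asymptotics}
As $x\to0$, uniformly in $\theta$,
\[
P=1-3x\,t_\varphi\sin^2\theta+O(x^3),\qquad f=\tfrac32x^{-1}t_\theta\sin^2\theta+O(x),\qquad k=1+O(x).
\]
\end{lem}
\begin{proof}
Let $s=-\log x$, so that $\partial_s$ is the outward unit normal of the level sets of $x$. Put $N_0=x^{-1}+x/4$ and $r_0=x^{-1}-x/4$. Then $\partial_sN_0=r_0$, $\partial_sr_0=N_0$ and $N_0^2-r_0^2=1$. By \eqref{FG},
\[
\log N=\log N_0+\tfrac12t_0x^3+O(x^5),\qquad
\log X=\log(r_0\sin\theta)+\tfrac12t_\varphi x^3+O(x^5).
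\]
The corrections to the leading terms are smooth functions of $x$ and $\cos\theta$. They can therefore be differentiated, and their $\theta$-derivatives contain a factor $\sin\theta$. In particular
\[
\partial_s\log N=\frac{r_0}{N_0}-\tfrac32t_0x^3+O(x^5),\qquad
\partial_s\log X=\frac{N_0}{r_0}-\tfrac32t_\varphi x^3+O(x^5).
\]
The tangential derivatives contribute $x^2\cdot O(x^3\sin\theta)\cdot O(1/\sin\theta)=O(x^5)$ to $\ip\alpha\beta$. So \eqref{R0} and \eqref{codazzi} give
\[
\mu=-\tfrac32(t_0+t_\varphi)x^3+O(x^5)=\tfrac32t_\theta x^3+O(x^5).
\]
Since $N^2X^2=x^{-4}\sin^2\theta\,(1+O(x^2))$, the expansion of $f$ follows.

The tangential derivatives contribute $\cos^2\theta+O(x^3)$ to $|\nabla X|^2$. The remaining part of $P$ is
\[
X^2\big((\partial_s\log X)^2-1\big)=r_0^2\sin^2\theta\,\big(1+O(x^3)\big)\big(r_0^{-2}-3t_\varphi x^3+O(x^5)\big).
\]
This gives the expansion of $P$. Finally $k-P=2X^2\mu=O(x)$.
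\end{proof}

\subsection{The Three Maximum Principles}

\subsubsection*{Step 1: $P\le1$, and the signs at infinity}

Let $\delta>0$ and $v=\max(P-1-\delta,0)$. By \eqref{innerbc} and Lemma \ref{asymptotics}, $v$ has compact support in $M\setminus\cA$. Multiply \eqref{R1} by $v$ and integrate by parts. There is no boundary term, because $N=0$ on $\partial M$. We get
\[
-\int_MNX^{-2}|\nabla v|^2=2\int_MN|E|^2v\ge0 .
\]
So $v$ is constant, hence zero. Letting $\delta\to0$ gives $P\le1$ on $M$.

The expansion of $P$ in Lemma \ref{asymptotics} now forces $t_\varphi\ge0$. Integrate the second equation in \eqref{codazzi} from each pole:
\[
t_\theta\sin\theta=\int_0^\theta t_\varphi\cos\vartheta\,d\vartheta=-\int_\theta^\pi t_\varphi\cos\vartheta\,d\vartheta .
\]
The first expression is nonnegative for $\theta\le\pi/2$, and the second for $\theta\ge\pi/2$. Therefore
\begin{equation}\label{sign}
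t_\theta\ge0\quad\text{on }S^2 .
\end{equation}

\subsubsection*{Step 2: $\mu\ge0$, and the lapse has no critical point off the axis}

By \eqref{sign} and Lemma \ref{asymptotics}, $f\ge-Cx$ near infinity for some constant $C$. By \eqref{innerbc}, $f=0$ on $\cA\cup\partial M$. So for $\delta>0$ the function $v=\max(-f-\delta,0)$ has compact support in $\Mo$. Multiplying \eqref{R2} by $v$ gives
\[
\int_MN^{-1}X^{-2}|\nabla v|^2=-2\int_MN|E|^2v\le0 .
\]
As before $v=0$, and so $f\ge0$. Thus $\mu\ge0$, and \eqref{R0} gives
\[
\ip{\nabla N}{\nabla X}\ge NX>0\quad\text{on }\Mo .
\]
Recall that $\nabla N\ne0$ on $\partial M$. We conclude that $\nabla N\neq0$ on $M\setminus\cA$. Equation \eqref{R4} therefore holds on all of $\Mo$, and the vector field $U$ is smooth on $M\setminus\cA$, up to $\partial M$.

\subsubsection*{Step 3: $k\equiv1$}

Let $L=\Delta+\ip{3\nabla N/N+U}{\nabla\,\cdot\,}$, and let $v$ be either $k-1$ or $1-k$. Then $Lv=0$ on $\Mo$, $v=0$ on $\cA$, and $v\to0$ at infinity. Suppose that $\sup v=2\delta>0$. The set $\mathcal K=\{v\ge\delta\}$ is a compact subset of $M\setminus\cA$, and the supremum is attained on it. Since $\Mo$ is connected, the strong maximum principle gives $v<2\delta$ on $\Mo$. So the supremum is attained on $\partial M$.

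We exclude this with a barrier. We have
\[
L\log N=3+\frac{2|\nabla N|^2}{N^2}+\frac{\ip U{\nabla N}}{N}.
\]
On $\mathcal K$, the field $U$ is bounded and $|\nabla N|$ is bounded below. So there is $\epsilon\in(0,1)$ with $L\log N>0$ on $\mathcal K_\epsilon=\mathcal K\cap\{0<N\le\epsilon\}$.

For $\eta>0$, the function $v+\eta\log N$ is a strict subsolution on $\mathcal K_\epsilon$, and it tends to $-\infty$ at $\partial M$. Its maximum over $\mathcal K_\epsilon$ is therefore attained where $v=\delta$ or $N=\epsilon$. Letting $\eta\to0$, we obtain
\[
\sup_{\mathcal K_\epsilon}v\le\max\Big(\delta,\ \max_{\mathcal K\cap\{N=\epsilon\}}v\Big)<2\delta .
\]
But a point of $\partial M$ where $v=2\delta$ is a limit of points of $\mathcal K_\epsilon$. This is a contradiction. Hence $\sup v\le0$ for both choices of $v$, and $k\equiv1$.

\subsection{Identification of the Metric}

Let $\nu=\nabla N/|\nabla N|$. By Step 3 and \eqref{R3}, $E(\nu)=-2\mu\nu$ on $\Mo$. The vector $\xi$ is orthogonal to $\nu$ and has eigenvalue $\mu$, and $E$ is trace-free. So the third eigenvalue is also $\mu$. In other words
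\begin{equation}\label{typeD}
E=\mu\,(g-3\nu\otimes\nu),\qquad \nabla^2N=N\big((1+\mu)g-3\mu\,\nu\otimes\nu\big).
\end{equation}
By continuity, \eqref{typeD} holds wherever $\nabla N\ne0$, with $\mu=-\frac12E(\nu,\nu)\ge0$.

The set of critical points of $N$ is compact and disjoint from $\partial M$. Let $N_*$ be the largest critical value, or $N_*=0$ if there is none, and let $\mathcal U=\{N>N_*\}$. The map $N:\mathcal U\to(N_*,\infty)$ is a proper submersion. Its large level sets are spheres, so all of its level sets are spheres.

By \eqref{typeD}, $\nabla|\nabla N|^2=2N(1-2\mu)\nabla N$. So $|\nabla N|$, and then $\mu$, are functions of $N$ on $\mathcal U$. The level sets are thus equidistant. By \eqref{typeD} again they are umbilic, with constant principal curvature $N(1+\mu)/|\nabla N|>0$. Consequently, for a fixed metric $h$ on $S^2$ and an arclength parameter $s$,
\begin{equation}\label{warped}
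g=ds^2+r(s)^2h,\qquad N=N(s),\qquad \frac{\dot r}{r}=\frac{N(1+\mu)}{\dot N}>0\qquad\text{on }\mathcal U .
\end{equation}
By \eqref{gauge}, the induced metrics on the level sets, multiplied by $N^{-2}$, converge to $h_0$ as $N\to\infty$. We may therefore take $h$ to be the unit round metric, and then $r/N\to1$.

The scalar curvature is $-6$, which means that $r(1+r^2-\dot r^2)$ is constant. Call the constant $2m$. Then
\[
\dot r^2=1+r^2-\frac{2m}r,\qquad \ddot r=r+\frac m{r^2},\qquad
-2\mu=E(\nu,\nu)=2-\frac{2\ddot r}{r}=-\frac{2m}{r^3}.
\]
In particular $m\ge0$. The last equation in \eqref{warped} becomes $\dot r\dot N=N\ddot r$, so $N/\dot r$ is constant. Its limit at infinity is $1$. Thus $(g,N)$ is given by \eqref{SAdS} on $\mathcal U$, and
\begin{equation}\label{gradN}
|\nabla N|=r+\frac{m}{r^2}\quad\text{on }\mathcal U .
\end{equation}

Suppose first that $N_*=0$. Then $\mathcal U$ is the interior of $M$, and $N=\sqrt V$ takes all positive values. So $m>0$ and $\mathcal U=\{r>r_h\}$. Its metric completion $M$ is Schwarzschild--anti-de Sitter space.

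Suppose next that $N_*>0$, and let $p$ be a critical point with $N(p)=N_*$. Since $\Delta N>0$ at $p$, the point $p$ is not a local maximum, so it lies in the closure of $\mathcal U$. Hence $\inf_{\mathcal U}|\nabla N|=0$. By \eqref{gradN}, this forces $m=0$ and $\inf_{\mathcal U}r=0$. So $\mathcal U$ is hyperbolic space with its origin removed, and its boundary in $M$ is the single point $p$. Then $\mathcal U$ is open and closed in the connected set $M\setminus\{p\}$. Therefore $M=\mathcal U\cup\{p\}$ is anti-de Sitter space.

This completes the proof of the Main Theorem. \qed

\begin{remark}
The sign of the cosmological constant enters through \eqref{R0}. For $\Lambda=3$, with $E=\Ric_g-2g$, that equation becomes $\ip{\nabla N}{\nabla X}=(\mu-1)NX$. The inequality $\mu\ge0$ then no longer excludes critical circles of the lapse.
\end{remark}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{simply}}

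We use the standard focusing argument in the optical metric $\hat g=N^{-2}g$; compare \cite{GSWW,Brendle}. Choose $R$ so large that $\{N\ge R\}$ is a collar over the sphere $\Sigma=\{N=R\}$, and $\Sigma$ has positive mean curvature with respect to the normal pointing to infinity. The interior of $M$ is homotopy equivalent to $M_R=\{0<N\le R\}$. Since $N$ vanishes to first order on $\partial M$, the metric $\hat g$ is complete on $M_R$.

Suppose that $M_R$ is not simply connected. Then its universal cover has at least two boundary components, each a copy of $\Sigma$. Fix one of them, $\Sigma_1$. The $\hat g$-distance $\ell$ from $\Sigma_1$ to the union of the others is realized by a geodesic $c$. This geodesic ends on a component $\Sigma_2$, and it meets the boundary only at its endpoints, orthogonally. Let $d_i$ be the $\hat g$-distance to $\Sigma_i$. It is smooth near every point of $c$ except possibly the endpoint opposite to $\Sigma_i$.

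The level sets of $d_i$ move with speed $N$ in the direction of their $g$-unit normal $\nu$. Let $H_i$ be their mean curvature, $\mathrm{II}$ their second fundamental form and $\Delta'$ their Laplacian, all with respect to $g$. By \eqref{static},
\[
\Delta'N=\Delta N-\nabla^2N(\nu,\nu)-H_i\,\nu(N)=-N\Ric_g(\nu,\nu)-H_i\,\nu(N).
\]
Let a prime on $H_i$ or $N$ denote the derivative along $c$ with respect to $d_i$. The first variation of the mean curvature gives
\[
H_i'=-\Delta'N-\big(|\mathrm{II}|^2+\Ric_g(\nu,\nu)\big)N=H_i\,\nu(N)-N|\mathrm{II}|^2 .
\]
Since $N'=N\nu(N)$, it follows that $(H_i/N)'=-|\mathrm{II}|^2\le0$.

On $\Sigma_i$ the normal $\nu$ points away from infinity, so $H_i<0$ there. Hence $H_1$ and $H_2$ are both negative at the midpoint of $c$. On the other hand $d_1+d_2\ge\ell$, with equality at the midpoint. The Hessian of $d_1+d_2$ is therefore nonnegative at that point. As $|\nabla d_1|_g=|\nabla d_2|_g$, its trace over the plane orthogonal to $c$ gives $H_1+H_2\ge0$. This contradiction proves the lemma. \qed

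\begin{thebibliography}{99}

\bibitem{AAEH} S. Alexakis, Z. An, A. Ellithy and L.-H. Huang, \emph{Existence of static vacuum extensions for Bartnik boundary data near Schwarzschild spheres}, arXiv:2411.02802.

\bibitem{ACD} M. T. Anderson, P. T. Chru\'sciel and E. Delay, \emph{Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant}, J. High Energy Phys. (2002), no. 10, 063.

\bibitem{AH} M. T. Anderson and M. Herzlich, \emph{Unique continuation results for Ricci curvature and applications}, J. Geom. Phys. \textbf{58} (2008), 179--207; erratum, \textbf{60} (2010), 1062--1067.

\bibitem{Biquard} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. \textbf{15} (2008), 1091--1099.

\bibitem{Borghini} S. Borghini, \emph{Static black hole uniqueness for nonpositive masses}, Nonlinear Anal. \textbf{220} (2022), 112843.

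\bibitem{BGH} W. Boucher, G. W. Gibbons and G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D \textbf{30} (1984), 2447--2451.

\bibitem{Brendle} S. Brendle, \emph{Constant mean curvature surfaces in warped product manifolds}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 247--269.

\bibitem{BM} G. L. Bunting and A. K. M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation \textbf{19} (1987), 147--154.

\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. \textbf{69} (2005), 111--136.

\bibitem{CH} P. T. Chru\'sciel and M. Herzlich, \emph{The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. \textbf{212} (2003), 231--264.

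\bibitem{CS} P. T. Chru\'sciel and W. Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. \textbf{42} (2001), 1779--1817.

\bibitem{DK} D. M. DeTurck and J. L. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 249--260.

\bibitem{DGSW} \'O. J. C. Dias, G. W. Gibbons, J. E. Santos and B. Way, \emph{Static black binaries in de Sitter space}, Phys. Rev. Lett. \textbf{131} (2023), 131401.

\bibitem{Ellithy} A. Ellithy, \emph{Local well-posedness of the Bartnik static extension problem near Schwarzschild spheres}, arXiv:2411.02801.

\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Annals of Mathematics Studies 178, Princeton University Press, 2012.

\bibitem{GSWW} G. J. Galloway, K. Schleich, D. M. Witt and E. Woolgar, \emph{Topological censorship and higher genus black holes}, Phys. Rev. D \textbf{60} (1999), 104039.

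\bibitem{Graham} C. R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{63} (2000), 31--42.

\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991), 186--225.

\bibitem{HW} B. Harvie and Y.-K. Wang, preprint on Minkowski inequalities and rigidity for static spaces with negative cosmological constant. (Cited from memory; not used in the proofs.)

\bibitem{HM} G. T. Horowitz and R. C. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D \textbf{59} (1998), 026005.

\bibitem{Israel} W. Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. \textbf{164} (1967), 1776--1779.

\bibitem{Kodama} H. Kodama, \emph{Perturbative uniqueness of black holes near the static limit in all dimensions}, Progr. Theoret. Phys. \textbf{112} (2004), 249--274.

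\bibitem{LN} D. A. Lee and A. Neves, \emph{The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass}, Comm. Math. Phys. \textbf{339} (2015), 327--352.

\bibitem{LR} P. G. LeFloch and L. Rozoy, \emph{Schwarzschild--de Sitter space is not rigid}, arXiv:2611.31019.

\bibitem{Nomizu} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

\bibitem{OAI} OpenAI, \emph{The Penrose inequality for maximal asymptotically hyperbolic initial data}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Qing} J. Qing, \emph{On the uniqueness of AdS space-time in higher dimensions}, Ann. Henri Poincar\'e \textbf{5} (2004), 245--260.

\bibitem{Robinson} D. C. Robinson, \emph{A simple proof of the generalization of Israel's theorem}, Gen. Relativity Gravitation \textbf{8} (1977), 695--698.

\bibitem{Wald} R. M. Wald, \emph{General relativity}, University of Chicago Press, 1984.

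\bibitem{Wang} X. Wang, \emph{On the uniqueness of the AdS spacetime}, Acta Math. Sin. (Engl. Ser.) \textbf{21} (2005), 917--922.

\end{thebibliography}

\end{document}
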